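\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\begin{center}
{\Large\bf A Critical Contact Process at Its Upper Critical Dimension
Converges to a Super Stable Process}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the discrete time contact process on $\Z$ with an infection kernel
that decays like $|x|^{-3/2}$. This is the boundary case $d=2\alpha$ of
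mean-field behaviour. The kernel is fixed, it is arbitrary at short distances,
and the infection rate is critical. We prove that the rescaled process
converges, in finite dimensional distributions, to the super $1/2$-stable
process. The scaling needs slowly varying corrections, and we show that the
expected number of infected sites tends to infinity. No small parameter is
assumed. As an application, the survival probability is regularly varying of
index $-1$, and the size of a surviving population is asymptotically
exponential.
\end{abstract}

\noindent\textit{AMS subject classifications.} Primary 60K35, 60J68;
secondary 82B43, 82B27.

\noindent\textit{Key words and phrases.} Super stable process, contact
process, oriented percolation, upper critical dimension, survival probability.

\section{Introduction}

\subsection{Motivation}

Many particle systems have superprocess limits when their parameters are
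allowed to move with the scale. Durrett and Perkins \cite{DP} proved this for
contact processes whose range grows. Cox and Perkins \cite{CP05,CP08} proved it
for Lotka--Volterra models that approach the voter model. He \cite{He} obtained
super stable limits in the latter regime for heavy tailed kernels, including a
borderline dimension where the mass is corrected by a logarithm. Behind these
theorems stands a stronger prediction: a \emph{fixed} system, observed at its
own critical point, should have such a limit whenever the dimension is at least
its upper critical dimension.

For the contact process and oriented percolation with a kernel of order
$|x|^{-d-\alpha}$, the upper critical dimension is expected to be
$2(\alpha\wedge2)$; see \cite{JOWH,JS}. Strictly above it, and for sufficiently
spread-out kernels, the lace expansion gives a great deal. It yields
super-Brownian limits and survival asymptotics for finite range
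\cite{HSl,HSa,HH}, and mean-field exponents and the limit of the two-point
function for long range \cite{CS}. That method needs a small parameter and a
convergent triangle diagram. For \emph{unoriented} long-range percolation,
Hutchcroft \cite{H1,H3} removed the small parameter and reached the boundary
case $d=3\alpha$. We know of no published scaling limit for an oriented
long-range model in its boundary case.

In this paper we prove the prediction for $d=2\alpha=1$, with no small
parameter. The difficulty is that in this case the a priori bounds allow
different parts of the infection to collide with probability of order one on
every scale. We have to show that they do not.

\subsection{Our model}

Let $K:\Z\to[0,\infty)$ be symmetric and summable. Independently for all
$x,y,t\in\Z$, draw a Poisson number of arrows with mean $K(y-x)$ from $(x,t)$
to $(y,t+1)$. Write $u\to v$ if there is a path of arrows, possibly empty, from
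$u$ to $v$. The contact process started from $S\subset\Z$ is
\[
\xi_t=\{y:\ (x,0)\to(y,t)\text{ for some }x\in S\},\qquad t=0,1,\dots
\]
Equivalently, this is oriented bond percolation with probabilities
$1-e^{-K(y-x)}$. Unless we say otherwise, $S=\{0\}$. Put
\[
m_t=E|\xi_t|,\qquad \chi=\sum_{t\ge0}m_t,\qquad \rho_t=P(\xi_t\neq\emptyset).
\]
Our only assumption is the following.

\medskip
\noindent{\bf(A)} $p$ is a symmetric probability on $\Z$ with
$p(x)\sim c_p|x|^{-3/2}$ as $|x|\to\infty$, where $c_p>0$.
\medskip

Let $\lambda_c$ be the supremum of those $\lambda$ for which $K=\lambda p$ has
$\chi<\infty$. Comparison with branching processes and with the oriented square
lattice gives $1\le\lambda_c<\infty$. By \cite{AB}, $\lambda_c$ is also the
threshold for survival, although we do not use this. The critical kernel is
$K_0=\lambda_cp$.

The limiting motion is the symmetric $1/2$-stable process with generator
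\[
\mathcal A\phi(x)=\lambda_cc_p\int\big(\phi(x+y)-\phi(x)\big)|y|^{-3/2}\,dy .
\]
Its characteristic exponent is $\sigma^2|\zeta|^{1/2}$, where
$\sigma^2=2\sqrt{2\pi}\lambda_cc_p$. A \emph{test function} is a bounded,
nonnegative Lipschitz function on $\mathbb R$. Let $\cU_t\phi$ solve
$\partial_t\cU=\mathcal A\cU-\cU^2$ with $\cU_0\phi=\phi$. For
$0<t_1<\dots<t_k$ and test functions $\phi_1,\dots,\phi_k$, set
\begin{equation}\label{u}
u=\cU_{t_1}\big(\phi_1+\cU_{t_2-t_1}(\phi_2+\dots+\cU_{t_k-t_{k-1}}\phi_k)\big).
\end{equation}
The super stable process with branching rate $2$ is characterized by
$E\exp(-\sum_iX_{t_i}(\phi_i))=e^{-X_0(u)}$. Its canonical measure satisfies
$\mathbb N_x[1-\exp(-\sum_iX_{t_i}(\phi_i))]=u(x)$; see \cite{P}.

\subsection{Main results}

In the three theorems we assume (A) and $K=K_0$. The first shows that the
mean-field law $m_n\to\text{const}$ fails, but only by a slowly varying factor.

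\begin{theorem}\label{mean}
The sequence $m_n$ is slowly varying, tends to infinity, and is $O(\log n)$.
\end{theorem}

Given a mass normalization $N'$, define
\[
b(N)=(Nm_N)^2,\qquad \ell_N=\frac{m_N}{N'},\qquad
X^N_t=\frac1{N'}\sum_{x\in\xi_{[Nt]}}\delta_{x/b(N)} .
\]

\begin{theorem}\label{main}
There is a sequence $N'$, regularly varying of index $1$, with the following
properties as $N\to\infty$.

(a) If $\xi_0=\{0\}$, then for all $t_i$ and $\phi_i$ as in \eqref{u},
\[
\ell_N^{-1}E\Big[1-e^{-\sum_iX^N_{t_i}(\phi_i)}\Big]\longrightarrow
\mathbb N_0\Big[1-e^{-\sum_iX_{t_i}(\phi_i)}\Big].
\]

(b) Let $\varphi\ge0$ be continuous with compact support, and infect the sites
$x$ at time $0$ independently with probabilities
$\varphi(x/b(N))/(\ell_Nb(N))$. Then the finite dimensional distributions of
$(X^N_t)_{t>0}$ converge to those of the super stable process with branching
rate $2$ started from $\varphi(x)\,dx$.
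\end{theorem}

As an application we identify $N'$ and obtain the analogue of the voter model
asymptotics in \cite{He}.

\begin{theorem}\label{surv}
We have $\rho_N\sim\ell_N$. In particular $N\rho_N$ is slowly varying, and
\[
P\big(|\xi_N|>y\,m_N/\rho_N\ \big|\ \xi_N\ne\emptyset\big)\longrightarrow e^{-y},
\qquad y>0 .
\]
\end{theorem}

\begin{remark}
The one-loop calculations in \cite{JOWH,JS} suggest that $m_n$ and $n\rho_n$
grow like $(\log n)^{1/7}$ and $(\log n)^{3/7}$. We do not prove these
exponents, nor tightness in path space. We use $\alpha<1$ to bound the
displacement of a path by its total length, so the boundary cases $d=2,3$ are
not covered. We also use that the infection spreads along paths, so the proof
does not apply to Lotka--Volterra models with fixed parameters.
\end{remark}

From Hutchcroft \cite{H1} we borrow the plan of restoring the long jumps
gradually, following the resulting differential equations, and starting them by
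a bootstrap. Corollary \ref{hydro} plays the role of the hydrodynamic condition
of \cite{H1,H3}. Its proof is the main new step. It includes a Cauchy--Schwarz
bound on pivotal arrows in the spirit of Aizenman, Kesten and Newman \cite{AKN}
and Newman \cite{N}.

Section 2 collects basic inequalities, and Section 3 contains the key estimate.
Theorems \ref{mean}, \ref{main} and \ref{surv} are proved in Sections 4, 5
and 6. The letters $c,C$ denote positive constants that may change from line to
line.

\section{Preliminaries}

In this section $K$ is a general kernel and $|K|=\sum_xK(x)$. Put $o=(0,0)$.
A vertex $z=(x,t)$ has \emph{level} $t_z=t$. An arrow $a$ from $(x,t)$ to
$(y,t+1)$ has \emph{time} $t$ and \emph{length} $|a|=|y-x|$. Let
\begin{gather*}
\cC=\{z:o\to z\},\qquad \hat\xi^z_t=\{y:(y,t)\to z\},\qquad
\tau_t(x)=P(x\in\xi_t),\\
T_k=\sum_t(t+1)^km_t,\qquad T=T_1,\qquad V=E|\cC|^2,\qquad W=E|\cC|^3 .
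\end{gather*}
The law of the arrow configuration $\omega$ is invariant under translations and
time reversal. We often use Mecke's formula
\[
E\sum_{a\in\omega}F(\omega-a,a)=\sum_aK(a)\,EF(\omega,a),
\]
where $K(a)$ is the mean number of arrows in the position of $a$.

\subsection{Submultiplicativity}

The Markov property gives $m_{s+t}\le m_sm_t$. Hence
$\sqrt{m_t}\le(m_s+m_{t-s})/2$. Averaging, for any nonempty
$J\subset\{0,\dots,t\}$ with $J=t-J$,
\begin{equation}\label{sq}
m_t\le\Big(\frac1{|J|}\sum_{s\in J}m_s\Big)^2 .
\end{equation}
Also, with $H(j)=\sum_{t\ge j}m_t$,
\begin{equation}\label{tail}
m_{t_0}\le\tfrac12\quad\Longrightarrow\quad H(j+t_0)\le\tfrac12H(j)
\quad\text{for all }j\ge0 .
\end{equation}
If $\chi<\infty$ then $m_t$ decays exponentially, and \eqref{tail} applies with
some $t_0\le2\sqrt T$. Since $T=\sum_jH(j)$ and $T_2\le2\sum_j(j+1)H(j)$, this
gives
\begin{equation}\label{T2}
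T_2\le CT^{3/2}.
\end{equation}
Finally, $\chi<\infty$ holds if and only if $m_t<1$ for some $t$. This is an
open condition in $\lambda$, so $\chi=\infty$ for $K_0$.

\subsection{Conditioning on paths}

Call a bond \emph{open} if it carries at least one arrow.

\begin{lemma}\label{path}
Let $\Gamma$ be a countable family of finite sets of bonds, and let
$\mathcal E$ be the event that some $\gamma\in\Gamma$ is entirely open. If
$F\ge0$ is an increasing function of the open bonds, then
\[
E[F;\mathcal E]\le P(\mathcal E)\sup_{\gamma\in\Gamma}E[F\mid\gamma\text{ open}].
\]
\end{lemma}

\begin{proof}
Enumerate $\Gamma$ and decompose $\mathcal E$ according to the first open
$\gamma$. Given that $\gamma$ is open, the other bonds are independent, and the
event that no earlier set is open is decreasing. Apply the Harris inequality.
\end{proof}

We take $\gamma$ to be a union of $j\in\{1,2\}$ paths from $o$. Each vertex of
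$\cC$ is reached from a vertex of $\gamma$ without using a bond of $\gamma$,
and such connections are no more likely than in the unconditioned model.
Therefore
\[
E[\,|\xi_t|\mid\gamma\text{ open}]\le j\sum_{s\le t}m_s .
\]
In the same way $E[\,|\hat\xi^z_{t+1}|\mid\gamma\text{ open}]\le j\chi$ when
$z$ is an endpoint of $\gamma$. The two sets depend on disjoint sets of bonds.
Lemma \ref{path} now gives
\begin{gather}
E|\xi_t|^2\le m_t\sum_{s\le t}m_s,\qquad V\le\chi T,\qquad W\le2\chi^2T_2,
\label{crude}\\
E\big[|\xi_t|\,|\hat\xi^z_{t+1}|;\,o\to z\big]\le\chi^2P(o\to z),\label{one}\\
E\big[|\xi_t|\,|\hat\xi^z_{t+1}|;\,o\to z,\,o\to w\big]
\le4\chi^2P(o\to z,\,o\to w).\label{two}
\end{gather}

\subsection{A comparison lemma}

For a function of $h>0$ we write $\dot X=-dX/dh$.

\begin{lemma}\label{ode}
Let $X,Y$ be positive and locally absolutely continuous. Suppose that, as
$h\to0$,
\[
h\dot X\le(a+o(1))X+CY,\qquad h\dot Y\ge(a'-o(1))Y,
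\]
where $a<a'$. Then $X=O(Y)$.
\end{lemma}

\begin{proof}
For small $h$, the ratio $R=X/Y$ satisfies $h\dot R\le-\frac12(a'-a)R+C$.
\end{proof}

\section{The key estimate}

Let $\mathcal K_R$ be the class of symmetric kernels $K\le K_0$ such that
$K(x)\ge K_0(x)/4$ for $|x|\le R$.

\begin{proposition}\label{key}
For every $B\ge1$ there is an $R$ such that no $K\in\mathcal K_R$ and $n\ge R$
satisfy
\begin{equation}\label{hyp}
m_n\ge1/B\qquad\text{and}\qquad m_t\le B\quad\text{for }n/4\le t\le n .
\end{equation}
\end{proposition}

The idea is as follows. Under \eqref{hyp}, a typical connection has bounded
width and many bottlenecks. Near most bottlenecks the infection is large on any
given scale. So on every scale one extra arrow has a good chance of creating a
bypass, and the bypasses from many scales make the width large.

\begin{proof}
Assume \eqref{hyp}. Constants in this proof depend only on $B$ and $p$. Define
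a measure on pairs $(\omega,z)$ by
\[
\M[F]=\sum_{z:\,t_z=n}E[F(\omega,z);\,o\to z].
\]
It has total mass $m_n\le B$ and is invariant under time reversal. The
\emph{backbone} consists of the vertices and arrows on paths from $o$ to $z$.
Call $t$ a \emph{cut time} if exactly one backbone arrow has time $t$, and call
that arrow a \emph{cut arrow}.

Let $I=[2n/5,3n/5]\cap\Z$. All times $t$ below lie within $n/20+1$ of $I$, so
$m_t$, $m_{n-t}$ and $m_{n-t-1}$ are at most $B$. For $\psi\ge0$,
\begin{equation}\label{bb}
\M\Big[\sum_{\substack{a\text{ in the backbone}\\ \text{with time }t}}\psi(|a|)\Big]
=m_tm_{n-t-1}\sum_vK(v)\psi(|v|)\le B^2\sum_vK_0(v)\psi(|v|).
\end{equation}

\medskip
\noindent\emph{Step 1: cut times have positive density.}
Given $\xi_t$ and $\hat\xi^z_{t+1}$, the number of arrows between these sets is
Poisson, with mean $\Lambda$ say. We have
\[
\sum_zE\Lambda\le|K_0|B^2,\qquad \sum_zE[1-e^{-\Lambda}]=m_n\ge1/B .
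\]
With $L=2|K_0|B^3$ it follows that $\sum_zP(\Lambda>L)\le1/(2B)$. Hence
\begin{equation}\label{cut}
\M(t\text{ is a cut time})=\sum_zE[\Lambda e^{-\Lambda}]\ge\frac{e^{-L}}{2B}=:c_1 .
\end{equation}

\medskip
\noindent\emph{Step 2: many cut times are good.}
Fix a scale $s\le n/20$ and put
\[
r=Ms^2,\qquad \kappa_s=\eta_1s,\qquad s'=\lceil\eta_2s\rceil .
\]
The constants $\eta_0,M,\eta_1,\eta_2$ will be chosen in this order,
independently of $s$, and $s$ is large in terms of them. A cut time $t\in I$ is
\emph{good} if the following hold.

\begin{enumerate}
\item[(G1)] In each of $[t-s,t-1]$, $[t+1,t+s]$ and $[t-s',t-1]$, at least a
fraction $\eta_0$ of the integers are cut times.
\item[(G2)] The backbone arrows with times in $[t-s,t+s]$ have total length at
most $r$.
\item[(G3)] $|U|\ge\kappa_s/(2B)$. Here $U$ is the set of $u$ such that $(u,t)$
is reached from a backbone vertex of level $t-s$ by a path of total length at
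most $r$, but is not reached from any backbone vertex of level $t-s'$.
\item[(G4)] $|Y|\ge\kappa_s/B$. Here $Y$ is the set of $y$ such that a backbone
vertex of level $t+1+s$ is reached from $(y,t+1)$ by a path of total length at
most $r$.
\end{enumerate}
We claim that the constants can be chosen so that
\begin{equation}\label{good}
\M[\#\{\text{good times}\}]\ge c_1|I|/2 .
\end{equation}

In a block of $s$ consecutive integers, only the first $\lceil\eta_0s\rceil$
cut times can fail the first requirement in (G1). The other two requirements
are similar. So at most $12\eta_0|I|$ cut times fail (G1), for every
$(\omega,z)$. We take $\eta_0=c_1/(48B)$.

Since $\sum_vK_0(v)(|v|\wedge r)\le C\sqrt r$, \eqref{bb} shows that (G2) fails
at a given $t$ on a set of mass at most $Cs/\sqrt r=C/\sqrt M$.

We turn to (G3), and fix $t$. For finite $S\subset\Z$ let
\[
\val(S)=\sum_{z:\,t_z=n}P\big((y,t)\to z\text{ for some }y\in S\big).
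\]
This is increasing, subadditive, translation invariant, and at most $B|S|$.
For $x\in\xi_{t-s}$ let $\cC_x$ be the set of vertices with levels in $[t-s,t]$
that are reached from $(x,t-s)$, but not from $(x',t-s)$ for any $x'<x$ in
$\xi_{t-s}$. Let $U_x$ be the set of $y$ such that $(y,t)\in\cC_x$ is reached
from $(x,t-s)$ by a path of total length at most $r$. Both sets are empty if
$x\notin\xi_{t-s}$. Put
\[
F_x=\val(U_x)\wedge\kappa_s,\qquad
S_x=\sum_{v\in\cC_x,\ t_v<t}\big(\#\{\text{arrows leaving }v\}-|K|\big).
\]
Whether $v\in\cC_x$ is decided below the level of $v$, and the sets $\cC_x$ are
disjoint. Hence
\[
\sum_xES_x^2=|K|\sum_{j=t-s}^{t-1}m_j\le Cs,\qquad
\sum_xEF_x^2\le\kappa_sBm_t\le C\kappa_s .
\]
Mecke's formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{score}
\sum_xE\sum_{a\text{ leaving }\cC_x}\big(F_x(\omega)-F_x(\omega-a)\big)
=\sum_xE[F_xS_x]\le C\sqrt{\kappa_ss},
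\end{equation}
where only arrows with times less than $t$ are counted. Every term on the left
is nonnegative. Indeed, removing an arrow that leaves $\cC_x$ does not change
$\cC_{x'}$ for $x'<x$, and it can only shrink $U_x$.

Given $(\omega,z)$, let $x(z)$ be the least $x\in\xi_{t-s}$ with
$(x,t-s)\to z$. Up to level $t$, every path from $(x(z),t-s)$ to $z$ lies in
$\cC_{x(z)}$. Under (G2), therefore, $U_{x(z)}\times\{t\}$ is connected to $z$.
A cut arrow $a$ with time in $[t-s,t-1]$ leaves $\cC_{x(z)}$, and for that
$x=x(z)$ the set $U_x(\omega-a)\times\{t\}$ is not connected to $z$. Now fix
$x$ and $a$ and condition on the arrows below level $t$. The expected number of
$z$ that are connected from $U_x(\omega)$ and not from $U_x(\omega-a)$ is
$\val(U_x(\omega))-\val(U_x(\omega-a))$. When $\val(U_x)\le\kappa_s$, this
equals $F_x(\omega)-F_x(\omega-a)$. So \eqref{score} yields
\[
\M\big[\#\{\text{cut times in }[t-s,t-1]\};\ \text{(G2)},\
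\val(U_{x(z)})\le\kappa_s\big]\le C\sqrt{\kappa_ss},
\]
and hence
\begin{equation}\label{fat}
\M\big(\text{(G1)},\ \text{(G2)},\ \val(U_{x(z)})\le\kappa_s\big)
\le C\sqrt{\eta_1}/\eta_0 .
\end{equation}
If $\val(U_{x(z)})>\kappa_s$ then $|U_{x(z)}|>\kappa_s/B$. By time reversal,
the bound in \eqref{fat} also holds for the event that (G1) and (G2) hold and
(G4) fails.

Next let $\mathcal R$ be the set of $y$ such that $(y,t)$ is reached from a
backbone vertex of level $t-s'$. Sum over this vertex $v$, and apply Lemma
\ref{path} to the paths from $v$ to $z$. Subadditivity of $\val$ gives
\[
\M[\val(\mathcal R)]\le m_{t-s'}\,m_{n-t+s'}\sum_{j=0}^{s'}E\val(\xi_j)
=m_{t-s'}\,m_{n-t+s'}\sum_{j=0}^{s'}m_{n-t+j}\le Cs'.
\]
Thus $\val(\mathcal R)\le\kappa_s/2$ outside a set of mass $C\eta_2/\eta_1$.
Since $U\supset U_{x(z)}\setminus\mathcal R$, the inequalities
$\val(U_{x(z)})>\kappa_s$ and $\val(\mathcal R)\le\kappa_s/2$ imply (G3).
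Taking $M$ large, then $\eta_1$ small, then $\eta_2$ small, we obtain
\eqref{good} from \eqref{cut}.

\medskip
\noindent\emph{Step 3: counting bypasses.}
Call $(a,t')$ an \emph{$s$-pair} for $(\omega,z)$ if $a$ is a position for an
arrow from $(u,t)$ to $(y,t+1)$, where $t$ is good, $u\in U$ and $y\in Y$, and
$t'$ is a cut time with
\[
\eta_0s'/2\le t-t'\le s'.
\]
By (G1), each good $t$ has at least $\eta_0s'/2$ such $t'$. By (G2) and because
$t$ is a cut time, $|y-u|\le3r$ for $u\in U$ and $y\in Y$. Suppose that
$3r\le R$. Then $K(v)|v|\ge cr^{-1/2}$ for $C\le|v|\le3r$. As $|Y|$ is large,
at least half of the pairs $(u,y)$ have $|y-u|\ge C$. So \eqref{good} gives
\begin{equation}\label{lower}
\Xi_s:=\M\Big[\sum_{s\text{-pairs }(a,t')}K(a)\frac{|a|}r\Big]
\ge c\,n\,s'\kappa_s^2\,r^{-3/2}\ge c_2n ,
\end{equation}
where $c_2>0$ does not depend on $s$. This is where the exponent $3/2$ enters.

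By Mecke's formula,
\[
\Xi_s=\M\Big[\sum_{t'}\sum_{a\in\omega}\frac{|a|}r\,
1\{(a,t')\text{ is an $s$-pair for }(\omega-a,z)\}\Big].
\]
In each nonzero term, the cut arrow $e$ of $\omega-a$ at time $t'$ is a
backbone arrow of $\omega$. Fix $\omega,z,t',e$, and call $a$
\emph{$s$-admissible} if it gives a nonzero term with this $e$. An admissible
arrow, on any scale, lies on every path from $o$ to $z$ that avoids $e$.

Let $a$ be $s$-admissible, with time $t$. Form a path $\gamma$ as follows. It
runs in the backbone of $\omega-a$ up to level $t-s$, follows the path in (G3),
crosses $a$, follows the path in (G4), and runs in the backbone of $\omega-a$
from level $t+1+s$ to $z$. Since $t'\ge t-s'$, the second requirement in (G3)
shows that $\gamma$ avoids $e$. Hence $\gamma$ contains all admissible arrows.
This has two consequences.

First, all $s$-admissible arrows have times in $(t',t'+s']\subset[t-s,t+s]$,
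where $\gamma$ has total length at most $5r$. So the sum of $|a|/r$ over them
is at most $5$.

Second, there is no $\tilde s$-admissible arrow when
$\eta_0\eta_2\tilde s/2>2s+1$. Such an arrow $\tilde a$ would have time greater
than $t+1+s$, so it would lie on the last part of $\gamma$. Its tail would then
be in the backbone of $\omega-a$, and hence reached from $e$. The connecting
path lies below $\tilde a$, so it is present in $\omega-\tilde a$. But $e$ is a
backbone arrow of $\omega-\tilde a$, and it precedes $\tilde a$ by at most
$\lceil\eta_2\tilde s\rceil$ steps. This contradicts (G3) for $\tilde a$.

Choose large scales $s_1<\dots<s_J$ with $\eta_0\eta_2s_{i+1}/2>2s_i+1$. Take
$R\ge20s_J+3Ms_J^2$. For each $(\omega,z,t',e)$ at most one of these scales
contributes, and it contributes at most $5$. By \eqref{lower} and \eqref{bb},
\[
Jc_2n\le\sum_{i\le J}\Xi_{s_i}\le5n|K_0|B^2 .
\]
This is false for large $J$.
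\end{proof}

\begin{corollary}\label{hydro}
For every $\delta>0$ there is an $R$ such that $T\le\delta\chi^2$ whenever
$K\in\mathcal K_R$ and $R\le\chi<\infty$.
\end{corollary}

\begin{proof}
Suppose that $T>\delta\chi^2$. By \eqref{sq}, $m_t\le\chi^2/(t+1)^2$, so
\eqref{tail} applies with $t_0=\lceil2\chi\rceil$. Hence for some
$L=L(\delta)$ the terms with $t>L\chi$ contribute at most $\delta\chi^2/3$ to
$T$. So do the terms with $t+1\le\delta\chi/3$. Thus some $n$ with
$\delta\chi/3-1<n\le L\chi$ has $m_n\ge c(\delta)$. Also $m_t\le C(\delta)$ for
$t\ge n/4$. For large $R$ this contradicts Proposition \ref{key}.
\end{proof}

\section{Proof of Theorem \ref{mean}}

\subsection{Restoring the long arrows}

For small $h>0$ define $\epsilon_h$ by $\sum_xK_0(x)\wedge\epsilon_h=h$, and
put
\[
D_h=K_0\wedge\epsilon_h,\qquad K_h=K_0-D_h .
\]
By (A), $\epsilon_h\asymp h^3$. Except at a locally finite set of $h$, the
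derivative $q_h=\dot K_h$ is the uniform distribution on $\{K_0>\epsilon_h\}$.
Therefore
\begin{equation}\label{q}
\|q_h\|_\infty\le Ch^2,\qquad \sum_x|x|q_h(x)\le Ch^{-2},\qquad
\sum_x|x|K_h(x)\le C/h .
\end{equation}
Each $K_h$ is at most $\theta K_0$ for some $\theta<1$, so it has
$\chi<\infty$, and $\chi\uparrow\infty$ as $h\downarrow0$.

From now on $\chi,T_k,V,W$ refer to $K_h$. We write $m^h_t$ and $\tau^h_t$ for
this kernel, and reserve $m_t$ and $\rho_t$ for $K_0$. Put
\[
\mu=T/\chi,\qquad A=\chi/\mu=\chi^2/T,\qquad
\Sigma=\sum_{t,x}|x|\tau^h_t(x).
\]
All these quantities are finite and locally absolutely continuous in $h$. Their
derivatives are computed term by term, by adding one arrow.

An arrow added from $u$ to $y$ creates the connection $o\to z$ exactly when
$o\to u$, $y\to z$ and $o\not\to z$. The first two events are independent.
Bounding the probability that they hold together with $o\to z$ by \eqref{one},
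we get
\begin{equation}\label{flow}
(m^h*m^h)_{n-1}-\|q_h\|_\infty\chi^2\,n\,m^h_n\ \le\ \dot m^h_n\ \le\
(m^h*m^h)_{n-1}.
\end{equation}
For the kernels $\theta K_h$ the same holds, with both bounds multiplied by
$\theta$.

\begin{proposition}\label{first}
As $h\to0$ we have $A\to\infty$ and
\begin{gather}
h\chi=1+O(1/A),\qquad |h\dot A|\le C,\qquad h\dot\chi/\chi\to1,\qquad
h\dot\mu/\mu\to1,\label{asy}\\
T_k\le C_k\mu^k\chi\quad(k\ge1),\qquad \Sigma\le C\chi^3.\label{mom}
\end{gather}
\end{proposition}

\begin{proof}
Given $R$, we have $\theta K_h\in\mathcal K_R$ for all $\theta\in[1/2,1]$ once
$h$ is small. So $A\to\infty$ by Corollary \ref{hydro}.

For the moment consider $\theta K_h$ with $1/2\le\theta<1$. Then $h\chi\to0$,
and \eqref{flow} gives $\dot\chi\ge\theta\chi^2(1-Ch^2T)$. By Corollary
\ref{hydro} there is an $h_0$, independent of $\theta$, such that
$\dot\chi\ge\chi^2/3$ whenever $h\le h_0$ and $4\le h\chi\le5$. There $h\chi$
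is strictly decreasing in $h$. So $h\chi\le4$ on $(0,h_0]$. Letting
$\theta\uparrow1$ gives the same bound for $K_h$. In particular
\begin{equation}\label{kappa}
\|q_h\|_\infty\chi^2\le\kappa\qquad(h\le h_0)
\end{equation}
for a constant $\kappa$. Summing \eqref{flow} now yields
\[
\chi^2-\kappa T\le\dot\chi\le\chi^2,\qquad
2\chi T-\kappa T_2\le\dot T\le2\chi T .
\]
The first pair says that $1/\chi$ has derivative $1-O(1/A)$, so $h\chi\to1$.
By \eqref{T2}, $T_2=o(\chi T)$. This proves the two limits in \eqref{asy} and
shows that $A$ is slowly varying. Karamata's theorem then gives
$h\chi=1+O(1/A)$.

The upper bound in \eqref{flow}, and its spatial version with \eqref{q}, give
\[
\dot T_k\le\sum_{j=0}^k\binom kjT_jT_{k-j},\qquad
\dot\Sigma\le2\chi\Sigma+C\chi^4,
\]
where $T_0=\chi$. Now \eqref{mom} follows from Lemma \ref{ode} with $a=2$,
using induction on $k$. Finally,
$|h\dot A/A|\le Ch(T/\chi+T_2/T)\le C/A$.
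\end{proof}

For small $h$, $\mu$ is strictly monotone in $h$. Let $A(n)$ be the value of
$A$ when $\mu=n$, extended as a constant for small $n$. By \eqref{asy},
\begin{equation}\label{An}
A(n)\to\infty,\qquad |A(n)-A(n')|\le C|\log(n/n')| .
\end{equation}

\subsection{A renewal approximation}

Let $f(t)=f_h(t)=m^h_{t-1}/\chi$ for $t\ge1$. This is a probability
distribution with mean $\mu$. Write $\hat f(z)=\sum_tf(t)e^{-zt}$. For
$0\le h'\le h$ define
\[
\bar m^{h,h'}_n=\chi\sum_{j\ge0}\big((h-h')\chi\big)^jf^{*(j+1)}(n+1),\qquad
\bar m_n=\bar m_n^{h,0}.
\]
As a function of $h'$, $\bar m^{h,h'}$ solves $\dot x_n=(x*x)_{n-1}$ and equals
$m^h$ at $h'=h$. By \eqref{flow} and \eqref{kappa}, $m^{h'}_n$ is a subsolution
and $e^{\kappa(h-h')n}m_n^{h'}$ is a supersolution. Induction on $n$ gives
\begin{equation}\label{sand}
e^{-\kappa(h-h')n}\,\bar m^{h,h'}_n\le m^{h'}_n\le\bar m^{h,h'}_n .
\end{equation}

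\begin{lemma}\label{smooth}
For small $h$ we have $\|f\|_2^2\le CA^2/\mu$, and
\[
|\hat f(i\omega)|\le1-c\min(1,\mu^2\omega^2),\qquad|\omega|\le\pi .
\]
\end{lemma}

\begin{proof}
By \eqref{mom}, $\hat f(1/\mu)\le1-c$. So \eqref{sand} gives
\[
\sum_{n\le\mu}m_n\le\frac{C\chi}{1-h\chi\hat f(1/\mu)}\le C\chi .
\]
By \eqref{sq}, it follows that $m_n\le CA(n)^2$ for all $n$. We use this to
bound $m^h_n$ for $n\le\mu$, and we use $m^h_n\le A^2$, from \eqref{sq}, for
$n>\mu$. With \eqref{An} this gives $\sum_n(m_n^h)^2\le CA^4\mu$, which is the
first claim.

Using arrows of one fixed displacement, we see that
$cm^h_t\le m^h_{t+1}\le Cm^h_t$. Hence $\sum_tf(t)\wedge f(t+1)\ge c$, and so
\begin{equation}\label{hf}
|\hat f(i\omega)|\le1-c\omega^2,\qquad|\omega|\le\pi .
\end{equation}
The two sides of $m^{h/2}\le\bar m^{h,h/2}$ both have total mass
$(2+o(1))\chi$. Therefore
\begin{equation}\label{geo}
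\Big\|f_{h/2}-\sum_{j\ge1}2^{-j}f_h^{*j}\Big\|_1\to0 .
\end{equation}
Now $f_h$ gives mass at least $1/2$ to $[0,2\mu]$. For a fixed large $j$,
$f_h^{*j}$ gives mass at least $1/2$ to $[4\mu,\infty)$. So \eqref{geo} shows
that the variance of $f$ is at least $c\mu^2$ for all small $h$. With the third
moment bound in \eqref{mom}, Taylor's formula proves the second claim for
$\mu|\omega|\le c_0$, for some $c_0>0$.

In particular $|\hat f(i\omega)|\le1-c'$ when $c_0/4\le\mu|\omega|\le c_0$,
where $0<c'\le1/2$. By \eqref{geo}, uniformly in $\omega$,
\[
|\hat f_{h/2}(i\omega)|\le\frac{|\hat f_h(i\omega)|}{2-|\hat f_h(i\omega)|}+o(1).
\]
So below some $h_1$, the bound $|\hat f(i\omega)|\le1-c'$ survives each halving
of $h$. Such a halving multiplies $\mu$ by at most $4$. This proves the bound
whenever $\mu|\omega|>c_0$ and $|\omega|\le c_0/(4\mu(h_1))$. The remaining
frequencies are covered by \eqref{hf}.
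\end{proof}

Given a large $N$, we now choose $h=h(N)$ so that
\begin{equation}\label{choice}
N=G\mu,\qquad G=\sqrt A .
\end{equation}
By \eqref{asy}, $h(N)$ is regularly varying of index $-1$. Also $G\to\infty$
and
\begin{equation}\label{sizes}
AN=G\chi,\qquad h\chi=1+O(G^{-2}),\qquad hN=O(1/G),\qquad A\sim A(N).
\end{equation}
Write $D=D_h$, regarded as a step of duration one, and let
\[
\bar\tau=\sum_{j\ge0}\tau^h*(D*\tau^h)^{*j},
\]
with convolution in space and time. Then $\sum_x\bar\tau_n(x)=\bar m_n$.

\begin{proposition}\label{renew}
Let $b\sim(AN)^2$ and $\zeta\in\mathbb R$. Uniformly for $t$ in compact subsets
of $(0,\infty)$,
\[
A^{-1}\sum_x\bar\tau_{[Nt]}(x)e^{i\zeta x/b}\longrightarrow
e^{-t\sigma^2|\zeta|^{1/2}} .
\]
\end{proposition}

\begin{proof}
Put $n=[Nt]$ and $\beta=\sigma^2|\zeta|^{1/2}$, and define
\[
F(z)=\chi^{-1}\sum_{s,x}\tau^h_s(x)e^{i\zeta x/b-z(s+1)},\qquad
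\vartheta=\chi\sum_xD(x)e^{i\zeta x/b}.
\]
By \eqref{mom}, $F=\hat f+O(G^{-2})$ on $\operatorname{Re}z\ge0$. Since
$D=K_0-K_h$, (A), \eqref{q} and \eqref{sizes} give
$\vartheta=1-(\beta+o(1))/G$. The sum in the proposition is the coefficient of
$e^{-z(n+1)}$ in $\chi\sum_j\vartheta^jF^{j+1}$.

Let $k=\lceil\sqrt G\rceil$. In a term with $j<k$, one of the $j+1$ durations
is at least $n/k$. So these terms contribute at most
$Ck^2\sup\{m^h_s:s+1\ge n/k\}$. Here $n/k\ge c\mu\sqrt G$. By \eqref{mom}, and
\eqref{sq} with $J=[s/3,2s/3]\cap\Z$, this contribution is smaller than any
power of $1/G$.

With $z=1/N+i\omega$, the remaining terms give
\[
\frac\chi{2\pi}\int_{-\pi}^{\pi}e^{z(n+1)}\,
\frac{\vartheta^kF(z)^{k+1}}{1-\vartheta F(z)}\,d\omega .
\]
The series converges because $|\vartheta F|\le h\chi\hat f(1/N)\le1-c/G$.

For $\mu|\omega|\ge G^{-1/8}$, Lemma \ref{smooth} gives $|F|\le1-cG^{-1/4}$.
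By Parseval's identity, $\int|F|^2d\omega\le CA^2/\mu$. This range therefore
contributes at most $CA^3Ge^{-cG^{1/4}}=o(1)$.

For $\mu|\omega|<G^{-1/8}$ we have
\begin{align*}
1-\vartheta F&=\mu(z+\beta/N)+o(1/G)+O(\mu^2|z|^2),\\
\vartheta^kF^{k+1}&=\hat f(z)^{k+1}+O(k/G).
\end{align*}
Dropping the error terms changes the integral by at most
\[
C\chi\int_{\mu|\omega|<G^{-1/8}}\Big(\frac{o(1/G)}{\mu^2|z|^2}+1+
\frac k{G\mu|z|}\Big)d\omega=o(A).
\]
Let $S$ have law $f^{*(k+1)}$ and put $v=(n+1-S)/N$. Substituting $y=N\omega$,
what remains is
\[
A\,E\Big[\frac1{2\pi}\int_{-G^{7/8}}^{G^{7/8}}
\frac{e^{(1+iy)v}}{1+iy+\beta}\,dy\Big].
\]
The expression in brackets is $O(\log G)$. It converges to $e^{-\beta v}$
uniformly for $v$ in compact subsets of $(0,\infty)$. Since
$ES/N=O(G^{-1/2})$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
By \eqref{sand}, \eqref{sizes} and Proposition \ref{renew},
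\begin{equation}\label{mA}
m_{[Nt]}\sim\bar m_{[Nt]}\sim A\sim A(N),\qquad t>0 .
\end{equation}
The theorem now follows from \eqref{An}.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Higher moments}

In this subsection $h\to0$ is a free parameter. For the kernel $K_h$ put
\[
g=V/\chi^3,\qquad Q=\sum_tE|\xi_t|^2 .
\]

\begin{proposition}\label{high}
The function $g$ is slowly varying at $0$, and
\[
g\le1/A,\qquad W\le CV^2/\chi,\qquad Q\le CV/\mu .
\]
\end{proposition}

\begin{proof}
The bound on $g$ is in \eqref{crude}. Add an arrow from a vertex of $\cC$.
Given $\cC$, the set of new vertices is stochastically contained in an
independent cluster. Hence
\begin{gather}
\dot V\le3\chi V,\qquad \dot W\le4\chi W+3V^2,\label{VW}\\
\dot Q\le\chi Q+2\sum_{t,j}m^h_j\,E\big[|\xi_t|\,|\xi_{t+j+1}|\big].\label{Qd}
\end{gather}

For a lower bound we use the damped moment
\[
\tilde V=\sum_{z,w}\pi(z,w),\qquad
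\pi(z,w)=e^{-6\kappa h(t_z+t_w)}P(o\to z,\,o\to w).
\]
The exponential factor contributes $12\kappa\sum t_z\pi(z,w)$ to
$\dot{\tilde V}$. An arrow added from $u$ to $y$ creates the event
$\{o\to z,o\to w\}$ in each of three disjoint cases:
\begin{enumerate}
\item[(i)] $o\to u$, $o\to w$, $y\to z$, and $o\not\to z$;
\item[(ii)] the same with $z$ and $w$ exchanged;
\item[(iii)] $o\to u$, $y\to z$, $y\to w$, and $o\not\to z$, $o\not\to w$.
\end{enumerate}
First ignore the requirements of non-connection. By the Harris inequality in
(i) and (ii), and independence in (iii), each case contributes at least
\[
\tilde V\sum_te^{-12\kappa h(t+1)}m_t^h=(1-o(1))\chi\tilde V .
\]
By \eqref{two} and \eqref{kappa}, the requirement $o\not\to z$ in (i) removes
at most $4\kappa\sum t_z\pi(z,w)$. The same bound holds in (ii).

In (iii), translate $y$ to $o$ and call the old source $o'$. By symmetry in $z$
and $w$, the amount removed is at most
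\[
2\|q_h\|_\infty\sum_{z,w}e^{-6\kappa h(t_z+t_w)}\sum_{o':\,t_{o'}<0}
E\big[\#\{u:t_u=-1,\ o'\to u\};\ o'\to z,\ o\to z,\ o\to w\big].
\]
Condition on the arrows with nonnegative times, and apply Lemma \ref{path} to
the paths from $o'$ to $\hat\xi^z_0\times\{0\}$. This replaces the number of
$u$ by $\chi$. Then apply Lemma \ref{path} to the pairs of paths from $o$ to
$z$ and $w$. Given such a pair, the expected number of $o'$ with $o'\to z$ is
at most $2(t_z+1)\chi$. So the amount removed is at most
$4\kappa\sum(t_z+1)\pi(z,w)$.

The terms containing $t_z$ cancel, and we obtain
\begin{equation}\label{Vt}
h\dot{\tilde V}\ge(3-o(1))\tilde V .
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{mom},
\[
0\le V-\tilde V\le Ch\sum_zt_zE[\,|\cC|;o\to z]\le Ch\sqrt{T_2W}
=o\big(\sqrt{\chi W}\big).
\]
So \eqref{VW} gives $h\dot W\le(4+o(1))W+6h\tilde V^2$. Lemma \ref{ode} with
$Y=h\tilde V^2$ and $a'=5$ shows that $W\le Ch\tilde V^2$. Hence
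$V\sim\tilde V$. Now \eqref{VW} and \eqref{Vt} show that $V$ is regularly
varying of index $-3$. Thus $g$ is slowly varying.

Finally, recall that $m_j^h\le m_j\le CA(j)$. For a fixed large $L$, the
indices $j\notin[\mu/L,L\mu]$ carry total $m^h$-mass at most $\chi/4$ when $h$
is small. For the other indices $m_j^h\le CA$. Applying Cauchy--Schwarz to the
first group in \eqref{Qd}, we get
\[
h\dot Q\le\big(\tfrac32+o(1)\big)Q+ChAV .
\]
Lemma \ref{ode} with $Y=\tilde V/\mu$ and $a'=2$ completes the proof.
\end{proof}

Return to $h=h(N)$ and define
\[
N'=\tfrac12gA^2N,\qquad \ell=\frac A{N'}=\frac2{gAN},\qquad b=b(N).
\]
Then $N'$ and $\ell$ are regularly varying, of indices $1$ and $-1$. Moreover
$\ell\sim\ell_N$, $\ell\ge2/N$ and $b\sim(G\chi)^2$.

\subsection{A branching process of clusters}

Start with a \emph{seed} of generation $0$ at $o$. Each seed grows its own
independent cluster with kernel $K_h$. Each vertex $(x,t)$ of that cluster also
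sends a Poisson number of \emph{long arrows}, with mean $D(v)$, to $(x+v,t+1)$.
The head of each long arrow is a seed of the next generation. Let
$\bar\xi_t(x)$ be the number of clusters that contain $(x,t)$. Then
$E\bar\xi_t(x)=\bar\tau_t(x)$.

The critical process can be built inside this one, level by level. Each
infected vertex is assigned to a cluster that contains it, and it uses the
ordinary and long arrows that it has in that cluster. These have not been
inspected before, and together they are Poisson with kernel $K_0$. Each newly
infected vertex chooses one incoming arrow as its \emph{parent} arrow. It is
assigned to the cluster of that arrow or, if the arrow is long, to the cluster
of the seed that the arrow creates. Thus $1_{\xi_t}\le\bar\xi_t$.

Define $\bar X^N_t$ from $\bar\xi$ in the same way as $X^N_t$ from $\xi$. By
\eqref{mA},
\begin{equation}\label{close}
E\big[\bar X^N_t(1)-X^N_t(1)\big]=o(\ell),\qquad t>0 .
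\end{equation}

Let $Z_j=\ell\sum\delta_{x/b}$, summed over the spatial positions $x$ of the
seeds of generation $j$. For $\phi\ge0$ put
\[
\Psi\phi(x)=\ell^{-1}E\Big[1-\exp\Big(-\ell\sum_{(y,t)\in\cC}\sum_v
D(v)\,\phi\Big(x+\frac{y+v}b\Big)\Big)\Big],
\]
where $\cC$ has kernel $K_h$. If $\ell\phi\le1$, the expected product of
$1-\ell\phi(x/b)$ over generation $j$ is $1-\ell\Psi^j\phi(0)$.

\begin{lemma}\label{euler}
For every test function $\phi$, we have $\Psi^j\phi\to\cU_t\phi$ uniformly
when $j/G\to t$. Consequently, if $j_i/G\to t_i$ and $u$ is as in \eqref{u},
\begin{equation}\label{Z}
\ell^{-1}E\big[1-e^{-\sum_iZ_{j_i}(\phi_i)}\big]\to u(0).
\end{equation}
\end{lemma}

\begin{proof}
Expand the exponential to second order. All estimates are uniform in $x$, and
over test functions with a common bound and Lipschitz constant.

By \eqref{q}, \eqref{mom}, \eqref{sizes} and (A), the linear term is
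\[
\phi(x)+\chi\sum_vK_0(v)\big(\phi(x+v/b)-\phi(x)\big)+O(G^{-2})
=\phi(x)+\frac{\mathcal A\phi(x)+o(1)}G .
\]
In the quadratic term we may replace $\phi(x+(y+v)/b)$ by $\phi(x)$, because
\begin{gather*}
\sum_vD(v)\big(1\wedge|v|/b\big)=O(h/G),\\
E\Big[|\cC|\sum_{(y,t)\in\cC}\big(1\wedge|y|/b\big)\Big]\le\sqrt{W\Sigma/b}
=O(V/G).
\end{gather*}
Since $\frac12\ell h^2V\sim1/G$, this term is $-(\phi(x)^2+o(1))/G$. The
remainder is $O(\ell^2h^3W)=O(G^{-2})$. Hence
\[
\Psi\phi=\phi+G^{-1}\big(\mathcal A\phi-\phi^2+o(1)\big).
\]
The functions $\cU_t\phi$ keep the bound and the Lipschitz constant of $\phi$,
and they are continuously differentiable in $t$ in the supremum norm. So
$\|\Psi\cU_{i/G}\phi-\cU_{(i+1)/G}\phi\|_\infty=o(1/G)$, uniformly for $i/G$
bounded. The map $\Psi$ is Lipschitz in the supremum norm, with constant
$h\chi=1+O(G^{-2})$. Summing the errors proves the first claim. The second
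follows from the branching property, since $\ell\to0$.
\end{proof}

\subsection{From generations to times}

\begin{lemma}\label{transfer}
Let $t>0$, let $\phi$ be a test function, and put $j=[G(t-\eta)]$. Then
\[
\lim_{\eta\to0}\limsup_{N\to\infty}\ \ell^{-1}E\big|\bar X^N_t(\phi)-Z_j(\phi)\big|=0 .
\]
\end{lemma}

\begin{proof}
Let $\eta<t/2$. Call a seed of generation $j$ \emph{regular} if its level is
within $\eta N/2$ of $(t-\eta)N$. The levels of generation $j$ have intensity
$(h\chi)^jf^{*j}$. By Chebyshev's inequality, the expected number of regular
seeds tends to $1$, and that of the other seeds of generation $j$ tends to $0$.

Let $\tilde X$ be the part of $\bar X^N_t$ that descends from regular seeds.
Proposition \ref{renew} gives $E\tilde X(1)\sim\ell\sim E\bar X^N_t(1)$. So we
may replace $\bar X_t^N$ by $\tilde X$. Let $\tilde M$ be the conditional mean
of $\tilde X(\phi)$ given the seeds of generation $j$. By Proposition
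\ref{renew} again, $\tilde M\le CZ_j(1)$ and
\[
E|\tilde M-Z_j(\phi)|\le\ell\,\big(\varepsilon(\eta)+o(1)\big),
\qquad\text{where }\varepsilon(\eta)\to0\text{ as }\eta\to0 .
\]

To bound $\tilde X(\phi)-\tilde M$, reveal one cluster at a time, together with
its long arrows. The resulting increments of the conditional mean are
orthogonal. Consider a seed that lies $n$ levels below $[Nt]$. By the Poisson
variance formula and Cauchy--Schwarz, its increment has second moment at most
$Cw(n)/(N')^2$, where
\[
w(n)=E|\xi_n|^2+\sum_{s<n}\big(hm^h_s+h^2E[\,|\cC|\,|\xi_s|\,]\big)\,
\bar m_{n-s-1}^2 .
\]
Here $\xi$ and $\cC$ have kernel $K_h$. Only $n\le2\eta N$ occurs, and the
expected number of seeds on each such level is at most $2hA$. For these $n$,
\eqref{sand} and \eqref{mA} give $\bar m_n\le CA(n)$. By Proposition
\ref{high}, for large $N$,
\[
\sum_{n\le2\eta N}w(n)\le Q+C(h\chi+h^2V)\,\eta NA^2
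\le Cg\chi A^2N\,(G^{-1}+\eta).
\]
Therefore $E(\tilde X(\phi)-\tilde M)^2\le C\ell\eta$ for large $N$.

Let $\delta>0$. The event $\{Z_j(1)>\delta\}$ has probability at most
$2\ell/\delta$. By Cauchy--Schwarz it contributes at most
$C\ell\sqrt{\eta/\delta}$ to $E|\tilde X(\phi)-\tilde M|$. Its complement
contributes at most
\[
CE[Z_j(1);Z_j(1)\le\delta]\le C\delta\,E\big[1-e^{-Z_j(1)/\delta}\big]
\le C\delta\ell
\]
for large $N$. The last step uses \eqref{Z} and
$\cU_s\theta=\theta/(1+\theta s)\le1/s$ for constants $\theta$. Let
$\eta\to0$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (a) follows from \eqref{close}, Lemma \ref{transfer} and \eqref{Z}.

For (b), first let the initial sites grow independent critical processes
$\xi^x$, and add up their measures. Part (a) applies to all translates of the
$\phi_i$, and the left side of (a) is equicontinuous under these translations.
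So the Laplace functionals of the sum converge to $\exp(-\int\varphi u\,dx)$.

By the same assignment of vertices as above, the true process can be built
inside this sum. It remains to compare the mean masses at $n=[Nt]$. When all
$\xi^x$ use the same arrows, time reversal and \eqref{crude} give
\[
\sum_yE|\xi^0_n\cap\xi^y_n|=E|\xi^0_n|^2\le CA^2N .
\]
By inclusion--exclusion, the mean masses differ by at most
\[
\frac1{N'}\cdot\frac C\ell\cdot\frac C{\ell b}\cdot A^2N
\le\frac C{\ell AN}\le\frac CA\longrightarrow0 .\qedhere
\]
\end{proof}

\section{Survival Asymptotics}

\begin{proof}[Proof of Theorem \ref{surv}]
By Theorem \ref{main}(a), for every $\theta>0$,
\begin{equation}\label{lap}
\ell^{-1}E\big[1-e^{-\theta X^N_1(1)}\big]\to\frac\theta{1+\theta}.
\end{equation}
Letting $\theta\to\infty$ gives $\liminf\rho_N/\ell\ge1$.

For the upper bound, fix $\eta\in(0,1/4)$ and put $j=[(1-2\eta)G]$. Modify the
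branching process so that the seeds of generation $j$ grow clusters with the
full kernel $K_0$ and create no further seeds. The critical process can still
be built inside it.

Let $S$ have law $f^{*j}$. By \eqref{mom}, the sixth central moment of $S$ is
$O(G^3\mu^6)$. So $P(S\ge(1-3\eta/2)N)=O(G^{-3})$. It follows that the clusters
of generation less than $j$ contain on average $O(\chi G^{-2})=o(N)$ vertices
above level $(1-3\eta/2)N$. Hence there is a level
$n_1\in[(1-3\eta/2)N,(1-\eta)N]$ on which their expected number of vertices is
$o(1)$.

Suppose that $\xi_N\ne\emptyset$, and follow parent arrows from level $N$ back
to level $n_1$. The vertex reached may be assigned to a generation less than
$j$. By the Markov property this has probability $o(1)\rho_{[\eta N]}$.
Otherwise some cluster of generation $j$ lives for at least $\eta N$ steps.
Thus
\[
\rho_N\le\ell\,\Psi^j\big(\rho_{[\eta N]}/\ell\big)+o(1)\rho_{[\eta N]} ,
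\]
where $\Psi$ acts on constant functions. On constants, $\Psi^j$ is increasing
and concave, and it vanishes at $0$. So $\Psi^j(y)\le(1+y/L)\Psi^j(L)$ for
every $L>0$. By Lemma \ref{euler},
\[
\Psi^j(L)\to\frac L{1+(1-2\eta)L}\le\frac1{1-2\eta}.
\]
Write $y_N=\rho_N/\ell_N$. Since $\ell_N$ is regularly varying of index $-1$,
\[
y_N\le\frac1{1-2\eta}+o(1)+\Big(\frac2{\eta L}+o(1)\Big)y_{[\eta N]} .
\]
For large $L$ this shows that $y_N$ is bounded. Letting $N\to\infty$, then
$L\to\infty$, and then $\eta\to0$ gives $\limsup y_N\le1$.

Therefore $\rho_N\sim\ell_N$, and $N'\sim m_N/\rho_N$. By \eqref{lap}, the
Laplace transform of $|\xi_N|/N'$ given $\xi_N\ne\emptyset$ converges to
$1/(1+\theta)$. This is the exponential law with mean $1$.
\end{proof}

\end{document}
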